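\documentclass[11pt,oneside]{amsart}
\usepackage[letterpaper,margin=2cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\epsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[The pulse becomes a gas]{The pulse becomes a gas:\\ large data for focusing NLS, and the kinetic equation without random phases}
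\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing nonlinear Schr\"odinger (NLS) equation with the large initial datum $\e^{-1}q_0$, where $q_0$ is a fixed, smooth, complex pulse with one hump. We prove that as $\e\to0$, at every time outside an explicit resonant set, the solution is a dense soliton gas. Its local spectral density and the weak limit of its intensity are given by a Lax--Levermore problem, and they evolve by the Zakharov--El kinetic equation. Nothing is random, the scattering data are not modified, and $q_0$ need not be analytic. For analytic $q_0$ the gas is already present at the end of the much shorter semiclassical time scale, where the intensity returns weakly to its initial profile. Finally, a trial soliton crosses the gas at the velocity predicted by kinetic theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

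A large pulse in a focusing integrable medium is made of many solitons, and kinetic theory treats many solitons as a gas. This paper asks whether the pulse, left to itself, ever behaves like the gas. We consider the Cauchy problem
\begin{equation}\label{large}
iu_\tau+\tfrac12u_{xx}+|u|^2u=0,\qquad u(x,0)=\e^{-1}q_0(x),\qquad \e\to0 .
\end{equation}
The substitution $t=\tau/\e$, $q=\e u$ turns it into the semiclassical problem
\begin{equation}\label{nls}
i\e q_t+\tfrac{\e^2}{2}q_{xx}+|q|^2q=0,\qquad q(x,0)=q_0(x),
\end{equation}
which is the compatibility condition of the Lax pair
\begin{equation}\label{lax}
\e\Phi_x=(z\sigma_3+Q)\Phi,\qquad
\e\Phi_t=\Big(iz^2\sigma_3+izQ+\tfrac i2\sigma_3(\e Q_x+|q|^2)\Big)\Phi,\qquad
Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.
\end{equation}
The customary spectral parameter is $k=iz$. For $z$ in $\HH=\{\Re z>0\}$ the two Jost solutions are
\[
\Phi=\phi\,e^{(zx+iz^2t)/\e},\qquad \Psi=\psi\,e^{-(zx+iz^2t)/\e},
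\]
where $\phi\to(1,0)^T$ as $x\to-\infty$ and $\psi\to(0,1)^T$ as $x\to+\infty$. The eigenvalues are the zeros of $a(z)=\det(\phi,\psi)$. Each carries a soliton of height $2\Re z$ and velocity $2\Im z$, and a norming constant $b$ defined by $\Phi=b\Psi$. A pulse contains of the order of $1/\e$ solitons, with eigenvalues close to the positive axis.

\medskip
\paragraph{\bf The kinetic equation.}
Let $f(y;x,\tau)$ be the density of solitons with eigenvalue $y$, and let $v_0(y)$ be their velocity in a vacuum. Zakharov \cite{Z} for dilute gases, and El and Kamchatnov \cite{El,EK} for dense ones, proposed the system
\begin{equation}\label{kinetic}
f_\tau+(vf)_x=0,\qquad
v(y)=v_0(y)+\frac1y\int\ln\Big|\frac{y+s}{y-s}\Big|\,\big(v(y)-v(s)\big)f(s)\dd s .
\end{equation}
Gases of maximal density, called condensates, were described in \cite{ET,KT}. Girotti, Grava, Jenkins, McLaughlin and Minakov \cite{GGJMM}, building on \cite{GGJM}, constructed a condensate for the modified KdV equation. They proved that the mean velocity of a trial soliton crossing it obeys \eqref{kinetic}. They proposed this property as the test of a soliton gas, and pointed to the small dispersion limit of KdV \cite{LL} as a natural example. Other rigorous work treats random sets of solitons \cite{GGMN} and the Toda lattice at thermal equilibrium \cite{Ag}; see also \cite{Do}. In these works the gas is prepared at the outset.

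For focusing NLS the norming constants have phases, and the kinetic description takes the phases to be random. Some such hypothesis is needed. For a real pulse $v_0=0$, so \eqref{kinetic} predicts that nothing moves, whereas the pulse in fact focuses. Numerical experiments with noise suggest that a gas emerges later \cite{Ge}. Congy and El \cite{CE} have recently conjectured that slowly varying random data resolve into a soliton gas at long times.

\medskip
\paragraph{\bf The semiclassical limit.}
The modulation equations of \eqref{nls} are elliptic, and the limit at fixed $t$ is very sensitive to analytic properties of the data \cite{CM}. Kamvissis, McLaughlin and Miller \cite{KMM} described it for reflectionless approximations of analytic pulses, given a suitable contour; the existence of the contour is studied in \cite{KR}. Lyng and Miller \cite{LM} reached the second caustic for $q_0=\sech x$. A special chirped family and the square barrier are treated in \cite{TVZ} and \cite{JM}. The genus of the oscillations grows at each caustic, so these methods are hard to continue to large $t$ when solitons are present. We know of no earlier description of a general pulse at $t\gg1$, and in particular none at $t\sim1/\e$, which is time of order one for \eqref{large}.

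\medskip
\paragraph{\bf Arithmetic in place of randomness.}
We do not follow the solution through its caustics. We show instead that the flow produces the missing disorder. The phase of the $j$-th soliton turns by the factor $e^{-2itz_j^2/\e}$. At $t=\tau/\e$ these factors form, locally in $j$, a quadratic sequence $e^{-i\pi\tau\alpha j^2}$. When $\tau\alpha$ is irrational, such a sequence cannot be interpolated by a meromorphic function with fewer zeros and poles than there are nodes. The ratio of the Jost solutions is such an interpolant. This bound on its zeros and poles is all that is needed to restore Lax--Levermore theory.

The bound is proved by Weyl's differencing, combined with compactness of subharmonic functions. That quadratic phases can act like random ones is known for Pad\'e approximants \cite{LS} and for power series \cite{EO}, and \cite{EO} also works with subharmonic limits. Our freedom to change the interpolant by an integer frequency is the one exploited in \cite{KMM,LM}.

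\section{Statement of the results}

\begin{assumption}\label{ass}
The datum $q_0=Ae^{iS}$ is a Schwartz function, $A>0$, the derivative $A'$ has exactly one zero, and $S'$ is bounded.
\end{assumption}

Let $A_*=\max A$. For $0<y<A_*$ let $x_-(y)<x_+(y)$ be the solutions of $A(x)=y$. The Weyl density, the total density of eigenvalues and the free velocity are
\begin{equation}\label{weyl}
f_0(y;x)=\frac{y\,\mathbf 1_{\{y<A(x)\}}}{\pi\sqrt{A(x)^2-y^2}},\qquad
\varrho(y)=\int_\R f_0\dd x,\qquad
v_0(y)=\frac1{\varrho(y)}\int_\R S'f_0\dd x .
\end{equation}
We also set
\[
\theta_+(y)=yx_++\int_{x_+}^\infty\big(y-\sqrt{y^2-A^2}\big)\dd x,\qquad
\alpha(y)=\frac{2}{\pi\varrho}\Big(\frac y\varrho\Big)',\qquad
G\mu(z)=\int_0^{A_*}\ln\Big|\frac{z+s}{z-s}\Big|\,\mu(s)\dd s .
\]
Let $\mu(\cdot\,;x,\tau)$ be the minimizer, unique by Lemma~\ref{compare}, of
\begin{equation}\label{energy}
\int_0^{A_*}\Big(\tfrac12G\mu(y)+y\big(x-\tau v_0(y)\big)-\theta_+(y)\Big)\mu(y)\dd y,\qquad 0\le\mu\le\varrho .
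\end{equation}
This is the problem of Lax and Levermore \cite{LL}, with $v_0$ in place of the KdV velocity $4y^2$.

We call $\tau\in\R$ \emph{non-resonant} if $\tau\alpha(y)\notin\Q$ for almost every $y\in(0,A_*)$. A family of times $t_\e$ with $\e t_\e\to\tau$ is \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(a)] $\tau$ is non-resonant;
\item[(b)] $\tau=0$, $|t_\e|\to\infty$, and $q_0$ is real-analytic on $\R$.
\end{itemize}

\begin{theorem}[\bf Resolution into a gas]\label{main}
Let $q$ solve \eqref{nls} under Assumption~\ref{ass}, and let $t_\e$ be admissible, with $\e t_\e\to\tau$. For every $x\in\R$ the following limits hold at time $t_\e$ as $\e\to0$, with $\mu=\mu(\cdot\,;x,\tau)$.
\begin{itemize}
\item[(i)] If $z_1,z_2,\dots$ are the eigenvalues of the truncated potential $q(\cdot,t_\e)\mathbf 1_{[x,\infty)}$, then $\e\sum_k\delta_{z_k}\to\mu(y)\dd y$ against test functions in $C_c(\HH)$.
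\item[(ii)] Uniformly in $x$,
\[
\int_x^\infty|q(\xi,t_\e)|^2\dd\xi\to4\int_0^{A_*}y\,\mu(y)\dd y .
\]
\item[(iii)] Locally uniformly in $\HH\setminus(0,A_*]$, we have $\e\ln\|\psi\|\to-G\mu$ and $\e\ln\|\phi\|\to-G(\varrho-\mu)$.
\end{itemize}
\end{theorem}

By (i), $\mu$ counts the solitons to the right of $x$. The density of the gas and its flux are therefore
\[
f=-\partial_x\mu,\qquad J=\partial_\tau\mu,
\]
and (ii) says that the solution of \eqref{large} satisfies $\e^2|u(\cdot,\tau)|^2\rightharpoonup4\int yf\dd y$. We write $Gf=-\partial_xG\mu$ and $GJ=\partial_\tau G\mu$.

\begin{theorem}[\bf The kinetic equation]\label{kin}
The distribution $f$ is a nonnegative measure, $f=f_0$ at $\tau=0$, and $f_\tau+J_x=0$. The functions $Gf$ and $GJ$ are bounded. There is a relatively closed set of points $(y,x,\tau)$ outside which $f=J=0$, and on which, almost everywhere,
\begin{equation}\label{ndr}
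Gf=y,\qquad GJ=y\,v_0(y).
\end{equation}
Moreover
\begin{equation}\label{weak}
\partial_\tau\big[\mu\,(y-Gf)\big]+\partial_x\big[\mu\,(yv_0-GJ)\big]=0
\end{equation}
in the sense of distributions.
\end{theorem}

The relations \eqref{ndr} are the dispersion relations of a condensate \cite{ET}. Wherever $f$ and $J$ are functions they give $J(y-Gf)=f(yv_0-GJ)$, which is the second equation in \eqref{kinetic} for $v=J/f$. The identity \eqref{weak} is that equation in divergence form, and requires no regularity.

\begin{corollary}[\bf Return of the initial profile]\label{return}
If $q_0$ is real-analytic and satisfies Assumption~\ref{ass}, then $|q(\cdot,t_\e)|^2\rightharpoonup|q_0|^2$ throughout the range $1\ll|t_\e|\ll1/\e$. In particular
\[
\lim_{|t|\to\infty}\ \limsup_{\e\to0}\ \sup_x\Big|\int_x^\infty\big(|q(\xi,t)|^2-|q_0(\xi)|^2\big)\dd\xi\Big|=0 .
\]
If $q_0$ is real and satisfies Assumption~\ref{ass}, then $\e^2|u(\cdot,\tau)|^2\rightharpoonup q_0^2$ at every non-resonant $\tau$.
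\end{corollary}

We finally apply the test of \cite{GGJMM}. Fix $y_*>A_*$ and $v_*,\gamma\in\R$, and put $z_*=y_*+i\e v_*/2$. The Darboux transformation \cite{MS}
\begin{equation}\label{darboux}
\tilde q=q+4y_*\frac{\chi_1\overline{\chi_2}}{\|\chi\|^2},\qquad \chi=\Phi(z_*)-e^{\gamma/\e}\Psi(z_*),
\end{equation}
gives a solution with one more soliton. It is taller than the solitons of the gas, and its free velocity in the time $\tau$ is $v_*$.

\begin{theorem}[\bf The trial soliton]\label{trial}
The equation
\[
G\mu(y_*;X,\tau)+y_*(X-\tau v_*)=\tfrac12\big(\gamma+G\varrho(y_*)\big)
\]
defines a Lipschitz curve $X(\tau)$. At admissible times the added mass satisfies, weak-$*$ in $L^\infty(\R)$,
\[
\frac1\e\int_{-\infty}^x\big(|\tilde q|^2-|q|^2\big)\dd\xi\ \rightharpoonup\ 2y_*+2\sgn\big(x-X(\tau)\big)\,\big(y_*-Gf(y_*;x,\tau)\big).
\]
The limit jumps by at least $4\sqrt{y_*^2-A_*^2}$ at $X(\tau)$, which locates the soliton. For almost every $\gamma$ and $\tau$,
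\[
\dot X=v_*+\frac1{y_*}\big(\dot X\,Gf(y_*)-GJ(y_*)\big),
\]
with $Gf$ and $GJ$ evaluated at $(X(\tau),\tau)$. This is the velocity law in \eqref{kinetic}.
\end{theorem}

\begin{remark}[Resonances]\label{res}
If $\alpha\ne0$ almost everywhere, only countably many $\tau$ are resonant. If all level sets of $\alpha$ have measure zero, only $\tau=0$ is resonant.

For analytic data the list is explicit. Put $w=\int_0^y\varrho$. Then $\mathrm d(y^2)/\mathrm dw=2y/\varrho$ and $\mathrm d^2(y^2)/\mathrm dw^2=\pi\alpha$. Since $\varrho\ge y(x_+-x_-)/(\pi A_*)$, the positive function $y/\varrho$ tends to $0$ as $y\to0$. Hence $\alpha\not\equiv0$, and $\alpha$ is constant only if $\varrho$ is. So for analytic data \emph{every} $\tau\neq0$ is non-resonant, unless $\varrho$ is constant. In that case the resonant set is $\pi\varrho^2\Q$.

Resonances cannot simply be ignored. For $q_0=\sech x$ we have $\varrho=1$. If $\e=1/N$ there is no radiation and the eigenvalues are $(j-\frac12)/N$ \cite{SY}, so $|q(x,t+\pi N/2)|=|q(x,t)|$. The focusing of the pulse at small $t$ \cite{KMM} is thus repeated near $\tau=\pi/2$, as in the Talbot effect. The same focusing shows that $|t_\e|\to\infty$ is needed in (b).
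\end{remark}

\begin{remark}[What is not proved]
We treat one hump only, and we give no rate of convergence. We identify the density of states and the weak limit, but not the statistics of the rapid oscillations. Our results therefore establish a deterministic counterpart of the conjecture of \cite{CE} for decaying pulses, and leave open its prediction for the distribution of $|q|^2$.
\end{remark}

\medskip
\paragraph{\bf Outline of the paper.}
Section~\ref{setup} collects the spectral input and a sampling lemma. Section~\ref{coherence} contains the main step, the lower bound on the number of zeros. Theorem~\ref{main} and Corollary~\ref{return} are proved in Section~\ref{variational}, and Theorems~\ref{kin} and~\ref{trial} in Section~\ref{dynamics}. The WKB analysis of the initial datum is in Appendix~\ref{wkb}.

\section{Setup of the asymptotic problem}\label{setup}

\subsection{Jost solutions and potentials}
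The solution $q$ remains in the Schwartz class, and we use the following standard facts \cite{FT}. The vectors $\phi,\psi$ are holomorphic in $\HH$. The functions $\Phi,\Psi$ solve both equations \eqref{lax}, so $a(z)$ and the norming constants do not depend on $(x,t)$. For fixed $\e$, as $z\to\infty$ in $\overline\HH$,
\begin{equation}\label{largez}
\e\ln\phi_1=-\frac1{2z}\int_{-\infty}^x|q|^2+O(z^{-2}),\qquad
\e\ln\psi_2=-\frac1{2z}\int_x^\infty|q|^2+O(z^{-2}).
\end{equation}
The zeros of $\psi_2(\cdot\,;x,t)$ are the eigenvalues of $q\mathbf 1_{[x,\infty)}$. Since $\e\partial_x\|\phi\|^2=-4\Re z\,|\phi_2|^2$, and similarly for $\psi$,
\begin{equation}\label{apriori}
\|\phi\|\le1,\qquad\|\psi\|\le1,\qquad\|\phi\|\,\|\psi\|\ge|a| .
\end{equation}

The Riesz measure of a subharmonic function $g$ is $\frac1{2\pi}\Delta g$. The function $-G\mu$ has Riesz measure $\mu(y)\dd y$. Comparing Riesz measures and boundary values gives
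\begin{equation}\label{weylpot}
Gf_0(z;x)=\Re\big(z-\sqrt{z^2-A(x)^2}\big),\qquad G\varrho(z)=\int_\R\Re\big(z-\sqrt{z^2-A^2}\big)\dd x .
\end{equation}
The integrand lies between $0$ and $A$. Hence $G\varrho$ is continuous on $\overline\HH$ and vanishes on $i\R$ and at infinity. The same holds for $G\mu$ whenever $0\le\mu\le\varrho$, because $G\mu$ and $G(\varrho-\mu)$ are both lower semicontinuous. We also note that $4\int y\varrho\dd y=\int A^2\dd x$.

We repeatedly use the following compactness theorem \cite[Theorem 4.1.9]{H}. Consider a sequence of subharmonic functions $g_n$ on a domain, locally uniformly bounded above. Either it tends to $-\infty$ locally uniformly, or a subsequence converges in $L^1_\loc$ to a subharmonic function $g$. In the second case the Riesz measures converge, and
\begin{equation}\label{hartogs}
\limsup_n\,\sup_K\,(g_n-h)\le\sup_K\,(g-h)\qquad\text{for $K$ compact and $h$ continuous.}
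\end{equation}
In particular, convergence in measure to an almost everywhere finite limit implies convergence in $L^1_\loc$.

\subsection{The spectral data}
Define the action $n(y)=-\frac1\pi\int_{x_-}^{x_+}\sqrt{A^2-y^2}\dd x$, so that $n'=\varrho$, and let $Z$ be its inverse function. Then
\begin{equation}\label{Zder}
Z'=1/\varrho(Z),\qquad (Z^2)''=\pi\alpha(Z).
\end{equation}

\begin{prop}\label{spectral}
\begin{itemize}
\item[(i)] $\e\ln|a|\to-G\varrho$ locally uniformly in $\HH\setminus(0,A_*]$.
\item[(ii)] Let $0<y<A_*$. For small $\e$ there are smooth complex functions $Z_\e,B_\e$ on the interval $|w-n(y)|\le\e^{1/2}$ such that
\begin{equation}\label{nodes}
\Phi\big(Z_\e(w)\big)=e^{B_\e(w)/\e}\,\Psi\big(Z_\e(w)\big)\qquad\text{whenever }w\in\e\Z .
\end{equation}
Locally uniformly in $y$, they satisfy
\begin{gather*}
Z_\e-Z=O(\e),\qquad\|Z_\e-Z\|_{C^2}=O(\e^{1/2}),\qquad\Im Z_\e=\tfrac\e2v_0(Z)+O(\e^{3/2}),\\
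B_\e''=O(\e^{-1/2}),\qquad\Re B_\e=(2\theta_+-G\varrho)(Z)+o(1).
\end{gather*}
\item[(iii)] If $q_0$ is real-analytic, then $Z_\e,B_\e$ can be taken holomorphic and uniformly bounded on a disc about $n(y)$ that does not depend on $\e$. On this disc $Z_\e\to Z$ and \eqref{nodes} holds.
\end{itemize}
\end{prop}

This is a Bohr--Sommerfeld rule, proved in Appendix~\ref{wkb}. We never need to know that it lists all the eigenvalues. Nor do we need to estimate the radiation, since (i) accounts for both.

\subsection{Subharmonic limits}
Fix $x$ and an admissible family $t_\e$. It suffices to prove Theorem~\ref{main} along a subsequence of any given sequence $\e\to0$, so we pass to subsequences freely. By \eqref{apriori} and Proposition~\ref{spectral}(i) we may assume that
\begin{equation}\label{limits}
\e\ln\|\phi\|\to g_1,\qquad\e\ln\|\psi\|\to g_2\qquad\text{in }L^1_\loc(\HH),
\end{equation}
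where $g_1,g_2\le0$ are subharmonic and $g_1+g_2\ge-G\varrho$. Denote their Riesz measures by $\mu_1,\mu_2$.

It is convenient to work with scalars. Let $\ell$ be a uniformly distributed unit row vector. For $\chi\in\C^2\setminus\{0\}$ the nonnegative quantity $\ln\|\chi\|-\ln|\ell\chi|$ has mean $\frac12$. By Fubini's theorem we can therefore choose $\ell=\ell_\e$ so that
\[
F=\ell\phi,\qquad H=\ell\psi\qquad\text{satisfy}\qquad\e\ln|F|\to g_1,\quad\e\ln|H|\to g_2\quad\text{in }L^1_\loc(\HH).
\]
At the \emph{nodes} $z_j=Z_\e(\e j)$, the relation \eqref{nodes} becomes
\begin{equation}\label{interp}
F(z_j)=e^{\Gamma_\e(\e j)/\e}H(z_j),\qquad\Gamma_\e=B_\e-2xZ_\e-2it_\e Z_\e^2 .
\end{equation}

The next lemma says that very small values count as zeros.

\begin{lemma}\label{sampling}
Let $L\to\infty$, and let $W_L$ be holomorphic on a disc $O$ of diameter $d$. Suppose that $L^{-1}\ln|W_L|$ is uniformly bounded above and converges in $L^1_\loc$ to a subharmonic function $U$. Let $\zeta_1,\dots,\zeta_p\in O$, depending on $L$, satisfy $|\zeta_i-\zeta_j|\ge|i-j|/(CL)$ and $L^{-1}\sum_j\delta_{\zeta_j}\to\sigma$. If
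\[
\limsup_L\ L^{-1}\ln\max_j|W_L(\zeta_j)|<U-2Cd\qquad\text{almost everywhere in }O,
\]
then the Riesz measure of $U$ is at least $\sigma$.
\end{lemma}

\begin{proof}
Let $P_L$ be the Lagrange polynomial of $W_L$ at these points. On $O$,
\[
|P_L|\le\max_j|W_L(\zeta_j)|\sum_{j=1}^p\frac{(CLd)^{p-1}}{(j-1)!\,(p-j)!}\le e^{2CLd}\max_j|W_L(\zeta_j)| .
\]
Hence $L^{-1}\ln|W_L-P_L|$ tends to $U$ in measure, and so in $L^1_\loc$. The function $W_L-P_L$ vanishes at every $\zeta_j$.
\end{proof}

\section{Loss of coherence}\label{coherence}

This section proves that the Jost solutions have at least as many zeros as there are nodes.

\begin{prop}\label{count}
For admissible times, $\mu_1+\mu_2\ge\varrho(y)\dd y$.
\end{prop}

\subsection{Non-resonant times}
Assume (a). We count zeros in windows that contain slowly growing numbers of nodes. Fix a compact interval $I\subset(0,A_*)$ and an open disc $O\supset I$ with closure in $\HH$. Let $s_k$ be the zeros of $FH$ in $O$, with multiplicity; there are $O(1/\e)$ of them. Put $L=\sqrt{\ln(1/\e)}$ and $\delta=\e L$, and for $y\in I$ define
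\[
N_\e(y)=\frac1L\,\#\{k:|s_k-y|<\delta\},\qquad
\Lambda_\e(y)=\e\sum_k\frac{\delta}{\delta^2+|s_k-y|^2}.
\]
Integrating term by term gives
\begin{equation}\label{integrals}
\limsup_{\e\to0}\int_IN_\e\dd y\le2(\mu_1+\mu_2)(I),\qquad\int_I\Lambda_\e\dd y\le C .
\end{equation}

\begin{lemma}\label{window}
Let $y\in I$ and $\tau\alpha(y)\notin\Q$. Along any sequence on which $\Lambda_\e(y)$ is bounded, $\liminf N_\e(y)\ge2\varrho(y)$.
\end{lemma}

Granting the lemma, for every $\kappa>0$ we have $\liminf(N_\e+\kappa\Lambda_\e)\ge2\varrho$ almost everywhere on $I$. Fatou's lemma and \eqref{integrals} give $2(\mu_1+\mu_2)(I)+C\kappa\ge2\int_I\varrho$. Letting $\kappa\to0$ proves Proposition~\ref{count} in case (a).

\begin{proof}[Proof of Lemma~\ref{window}]
We may assume that $N_\e(y)$ converges. Write $\varrho=\varrho(y)$ and $\alpha=\alpha(y)$, and use the local variable $\zeta=(z-y)/\delta$.

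\emph{Step 1: normalization.} On $O$ write $F=e^{p}\prod(z-s_k)$, where the product runs over the zeros of $F$. The harmonic function $\e\Re p$ is bounded in $L^1(O)$, so $p',p''=O(1/\e)$ near $I$.

Call a zero \emph{near} if $|s_k-y|<4\delta$, and \emph{far} otherwise. Since $\Lambda_\e(y)$ is bounded, there are $O(L)$ near zeros, and $\sum_{\rm far}|s_k-y|^{-2}=O(1/(\e\delta))$. Consider the logarithm of $e^p\prod_{\rm far}(z-s_k)$ on $|z-y|\le3\delta$. Its second derivative is $O(1/(\e\delta))$. Its first derivative $c_F$ at $y$ is $O(\e^{-3/2})$, by the Cauchy--Schwarz inequality. With a suitable constant $C_F$, and with $\zeta^{(k)}=(s_k-y)/\delta$, we obtain
\[
\tilde F(\zeta):=C_F\,e^{-c_Fz}F(z)=e^{O(L)}\prod_{\rm near}\big(\zeta-\zeta^{(k)}\big),\qquad|\zeta|\le3 .
\]
Define $\tilde H$ in the same way. The functions $L^{-1}\ln|\tilde F|$ and $L^{-1}\ln|\tilde H|$ are bounded above and bounded in $L^1$. Along a subsequence they converge to subharmonic functions $U_1$ and $U_2$.

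\emph{Step 2: the phases.} Number the nodes of Proposition~\ref{spectral}(ii) so that $z_0=y+O(\e)$, and let $\zeta_j$ be their local coordinates. With $h=1/(\varrho L)$, for $|j|\le2\varrho L$,
\begin{equation}\label{lattice}
\zeta_j=\zeta_0+jh+O(\e^{1/2}),\qquad\zeta_0=O(1/L).
\end{equation}
By \eqref{interp}, $\tilde F(\zeta_j)=\beta_j\tilde H(\zeta_j)$, where $\ln\beta_j$ is the sum of a constant, the corresponding value of $\Gamma_\e/\e$, and $(c_H-c_F)z_j$. The second differences of $z_j$ are $O(\e^2)$. So Proposition~\ref{spectral}(ii) and \eqref{Zder} give
\[
\ln\beta_{j+1}-2\ln\beta_j+\ln\beta_{j-1}=-2\pi i\,\e t_\e\alpha+O(\e^{1/2}).
\]
Fix integers $m\ge1$ and $l$, and put $\eta_\e=m\e t_\e\alpha-l$. Then $\eta_\e\to\eta=m\tau\alpha-l$, and $\eta\neq0$ because $\tau\alpha$ is irrational. Summing second differences, we find
\begin{equation}\label{ratio}
\beta_{j+m}/\beta_j=b\,e^{-2\pi i\eta_\e j}\big(1+O(L\e^{1/2})\big),\qquad b=\beta_m/\beta_0 .
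\end{equation}

\emph{Step 3: differencing.} For $|\zeta|\le2$ define
\[
W(\zeta)=\frac{\tilde F(\zeta+mh)\tilde H(\zeta)-b\,e^{-2\pi i\eta_\e(\zeta-\zeta_0)/h}\,\tilde H(\zeta+mh)\tilde F(\zeta)}{1+|b|}.
\]
The functions $\tilde F,\tilde H$ and their derivatives are $O(e^{CL})$. By \eqref{lattice} and \eqref{ratio}, at the nodes in the unit disc,
\[
|W(\zeta_j)|\le\e^{1/2}e^{CL}=e^{-L^2/2+CL}.
\]
Along a further subsequence, $L^{-1}\ln\frac1{1+|b|}\to\kappa_1$ and $L^{-1}\ln\frac{|b|}{1+|b|}\to\kappa_2$ in $[-\infty,0]$, with $\max(\kappa_1,\kappa_2)=0$. The two terms of $W$ then have the exponential rates
\[
U_1+U_2+\kappa_1\qquad\text{and}\qquad U_1+U_2+\kappa_2+2\pi\eta\varrho\Im\zeta .
\]
Since $\eta\ne0$, these rates differ almost everywhere, so the terms do not cancel. Thus, in measure and hence in $L^1_\loc$,
\[
L^{-1}\ln|W|\to U_1+U_2+\max\big(\kappa_1,\ \kappa_2+2\pi\eta\varrho\Im\zeta\big).
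\]
By Lemma~\ref{sampling}, the Riesz measure of this limit gives the open unit disc a mass of at least $2\varrho$. The Riesz measure of the last term is either zero or $|\eta|\varrho$ times length on one horizontal line. Hence the Riesz measure of $U_1+U_2$ gives the disc a mass of at least $2\varrho(1-|\eta|)$, and so $\lim N_\e(y)\ge2\varrho(1-|\eta|)$. By Dirichlet's theorem, $m$ and $l$ can be chosen to make $|\eta|$ as small as we like.
\end{proof}

\subsection{Intermediate times for analytic data}
Assume (b). One shift now suffices, and it can be made on a disc of fixed size. Take the disc of Proposition~\ref{spectral}(iii), shrunk so that $Z$ is conformal on it, and regard $F$ and $H$ as functions of $w$ through $z=Z_\e(w)$. Put
\[
E(w)=\exp\frac{\Gamma_\e(w+\e)-\Gamma_\e(w)}\e,\qquad
R(w)=\frac{F(w+\e)H(w)}{F(w)H(w+\e)},\qquad
W=F(w)H(w+\e)\,(R-E).
\]
The function $W$ is holomorphic, and by \eqref{interp} it vanishes on $\e\Z$.

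A family of subharmonic functions that is bounded in $L^1_\loc$ has gradients bounded in $L^1_\loc$, by the Riesz decomposition. Applied to $\e\ln|F|$ and $\e\ln|H|$, this shows that $\ln|R|$ is bounded in $L^1_\loc$. On the other hand,
\[
\ln|E|=2t_\e\big(\Im(Z^2)'+o(1)\big)+O(1).
\]
By Remark~\ref{res}, $(Z^2)'$ is not constant, so its imaginary part is nonzero almost everywhere. Therefore $\big|\ln|E|\big|\to\infty$ almost everywhere, while $\e\ln|E|\to0$ locally uniformly.

It follows that $\big|\ln|E/R|\big|\to\infty$ in measure, and hence that $\e\ln|R-E|\to0$ in measure. So $\e\ln|W|\to(g_1+g_2)\circ Z$ in $L^1_\loc$. The Riesz measure of this limit is at least $\mathrm dw=\varrho\dd y$ on the real axis. This completes the proof of Proposition~\ref{count}.\qed

\subsection{The count is exact}

\begin{corollary}\label{exact}
We have $\mu_1+\mu_2=\varrho(y)\dd y$, $g_1=-G\mu_1$ and $g_2=-G\mu_2$.
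\end{corollary}

\begin{proof}
By Proposition~\ref{count}, $g_1+g_2+G\varrho$ is subharmonic in $\HH$. It lies between $0$ and $G\varrho$, so it vanishes by the maximum principle. This gives the first claim. For $k=1,2$ the function $g_k+G\mu_k$ is then harmonic and bounded in modulus by $G\varrho$, so it vanishes too.
\end{proof}

\section{The variational problem and proof of Theorem~\ref{main}}\label{variational}

\subsection{A comparison principle}
The set $\{0\le\mu\le\varrho\}$ is weakly compact in $L^1$. The functional \eqref{energy} is weakly continuous on it, because $G\varrho$, $\theta_+$ and $v_0$ are bounded. So a minimizer exists. Its variational derivative is the continuous function
\begin{equation}\label{D}
D(y)=G\mu(y)+y\big(x-\tau v_0(y)\big)-\theta_+(y),\qquad0<y<A_*,
\end{equation}
and minimality implies
\begin{equation}\label{EL}
\mu=0\ \text{ a.e.\ on }\{D>0\},\qquad\mu=\varrho\ \text{ a.e.\ on }\{D<0\}.
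\end{equation}
Let $\omega(z)=\Re\big(z-\sqrt{z^2-A_*^2}\big)$. By \eqref{weylpot} it is the potential of a positive density, and $\omega(y)=y$ on $[0,A_*]$.

\begin{lemma}\label{compare}
Let $0\le\mu,\mu'\le\varrho$ satisfy \eqref{EL} at $(x,\tau)$ and $(x',\tau')$ respectively. Suppose that $c\ge0$ and $x-x'-(\tau-\tau')v_0\le c$ on $(0,A_*)$. Then
\[
P:=G\mu'-G\mu-c\,\omega\le0\qquad\text{in }\HH .
\]
In particular, \eqref{EL} determines $\mu$ uniquely.
\end{lemma}

\begin{proof}
On $(0,A_*)$ we have $D'-D\ge P$. Where $P>0$ we thus have $D'>0$ or $D<0$, and in either case $\mu'\le\mu$ almost everywhere. So $P$ is subharmonic on the open set $\{P>0\}$. As $P$ is continuous and vanishes on $i\R$ and at infinity, this set is empty.
\end{proof}

At $\tau=0$ the minimizer is explicit:
\begin{equation}\label{initial}
\mu(y;x,0)=\int_x^\infty f_0(y;\xi)\dd\xi .
\end{equation}
Indeed, for this density \eqref{weylpot} gives $D(y)=\int_{x_+}^x\Re\sqrt{y^2-A^2}\dd\xi$. This is positive exactly when $x>x_+$, where $\mu=0$. It is negative exactly when $x<x_-$, where $\mu=\varrho$.

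\subsection{Identification of the limit}
Let $D$ be the function \eqref{D} formed with $\mu_2$. We show that $\mu_2$ satisfies \eqref{EL}. At a node $z_j$ with real part $y$, Proposition~\ref{spectral}(ii) and Corollary~\ref{exact} give
\[
\Re\Gamma_\e=2\theta_+-G\varrho-2y(x-\tau v_0)+o(1)=(g_1-g_2-2D)(y)+o(1).
\]
Suppose that $D(y_0)>0$. The functions $g_1,g_2,D$ are continuous. By \eqref{interp} and \eqref{hartogs}, at the nodes in a small disc about $y_0$ we have, for small $\e$,
\[
\e\ln|F(z_j)|\le g_1(y_0)-D(y_0).
\]
Partition the real diameter of this disc into intervals of length $\e^{1/2}$ in the variable $w$. Take the nodes that Proposition~\ref{spectral}(ii) provides on each, and discard those within $C\e$ of its ends. The remaining nodes have increasing real parts with gaps at least $\e/C$, and their limiting density is $\varrho$. Here $C$ stays bounded as the disc shrinks.

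If the disc is small enough, Lemma~\ref{sampling} applies to $F$ with $L=1/\e$. It gives $\mu_1\ge\varrho$, that is $\mu_2=0$, near $y_0$. If $D(y_0)<0$, the same argument applied to $H$ gives $\mu_2=\varrho$ near $y_0$. By Lemma~\ref{compare},
\[
\mu_2=\mu(\cdot\,;x,\tau),\qquad\mu_1=\varrho-\mu(\cdot\,;x,\tau).
\]

Part (iii) of Theorem~\ref{main} follows. The upper bounds are \eqref{hartogs}. The lower bounds follow from the upper ones, the inequality $\|\phi\|\|\psi\|\ge|a|$, and Proposition~\ref{spectral}(i).

\subsection{Mass and eigenvalues}
For a nonnegative superharmonic function $V$ on $\HH$ put
\[
m_V(R)=\frac{2R}\pi\int_{-\pi/2}^{\pi/2}V(Re^{i\varphi})\cos\varphi\dd\varphi .
\]
For the Green function with pole $s$ this equals $2\Re s\,\min(1,R^2/|s|^2)$. By the Riesz--Herglotz representation, $m_V$ is therefore nondecreasing for every such $V$.

Take $V_1^\e=-\e\ln|\phi_1|$ and $V_2^\e=-\e\ln|\psi_2|$. By \eqref{largez}, for all $R$,
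\[
m_{V_k^\e}(R)\le\tfrac12M_k^\e,\qquad M_1^\e=\int_{-\infty}^x|q|^2,\qquad M_2^\e=\int_x^\infty|q|^2 .
\]
Along a subsequence, $M_k^\e\to M_k$, and $V_k^\e\to V_k$ in $L^1_\loc$ and almost everywhere. Since $|\phi_1|\le\|\phi\|$ and $|\psi_2|\le\|\psi\|$, we have $V_k\ge G\mu_k$. For almost every $R>A_*$, Fatou's lemma gives
\[
M_k\ge2m_{V_k}(R)\ge2m_{G\mu_k}(R)=4\int y\,\mu_k\dd y .
\]
By conservation of mass, both ends add up over $k=1,2$ to $\int A^2$. So all these inequalities are equalities. This proves (ii) for each fixed $x$.

It also shows that $V_2-G\mu_2$ vanishes almost everywhere in $|z|>A_*$. This function is nonnegative and superharmonic on the connected set $\HH\setminus(0,A_*]$, so it vanishes there. Thus $\e\ln|\psi_2|\to-G\mu$ in $L^1_\loc(\HH)$, and taking Riesz measures proves (i).

It remains to prove uniformity in (ii). The limit equals $\lim_{y\to\infty}2yG\mu(y)$, so it is Lipschitz in $x$ by Lemma~\ref{compare}. By \eqref{EL} it tends to $0$ as $x\to+\infty$ and to $\int A^2$ as $x\to-\infty$. Since the functions $M_2^\e$ are monotone in $x$, with the same limits at infinity, the convergence is uniform. This completes the proof of Theorem~\ref{main}.\qed

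Corollary~\ref{return} follows from (ii), \eqref{initial} and the identity $4\int yf_0\dd y=A^2$. If its iterated limit failed, we could select $\e_k\to0$ and $|t_k|\to\infty$ with $\e_kt_k\to0$ contradicting (ii). For real $q_0$ we have $v_0=0$, so $\mu$ does not depend on $\tau$.

\section{Dynamics of the gas and proof of Theorems~\ref{kin} and~\ref{trial}}\label{dynamics}

\subsection{The kinetic equation}
By Lemma~\ref{compare}, $G\mu(z;x,\tau)$ is Lipschitz in $(x,\tau)$, and
\begin{equation}\label{lip}
0\le Gf\le\omega,\qquad|GJ|\le\omega\,\sup|S'| .
\end{equation}
The continuity equation holds by the definition of $f$ and $J$, and the initial value is \eqref{initial}.

To see that $f\ge0$, apply Lemma~\ref{compare} with $\tau'=\tau$ and $c=x-x'>0$. At almost every $y$ where $\mu'<\mu$ we have $D\le0\le D'$ by \eqref{EL}. Then $P(y)=D'-D\ge0$, so $P$ attains its maximum $0$ at $y$. On the other hand, by Fatou's theorem on Poisson integrals, for almost every $y$ the derivative $\partial_\eta P(y+i\eta)$ has a limit as $\eta\downarrow0$, and this limit is at least $\pi(\mu-\mu')(y)$. At a maximum it cannot be positive. Hence $\mu'\ge\mu$ almost everywhere.

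The function $D$ is continuous in $(y,x,\tau)$ and Lipschitz in $(x,\tau)$, with
\[
D_x=y-Gf,\qquad D_\tau=GJ-yv_0 .
\]
By \eqref{EL}, $f$ and $J$ vanish outside $\{D=0\}$. The gradient of a Lipschitz function vanishes almost everywhere on a level set, which gives \eqref{ndr}. For the same reason
\[
\mu\,\nabla_{x,\tau}D=\varrho(y)\,\nabla_{x,\tau}\min(D,0)\qquad\text{almost everywhere.}
\]
The curl of the right side is zero, and this is \eqref{weak}.\qed

\subsection{The trial soliton}
Put
\[
D_*(x,\tau)=G\mu(y_*;x,\tau)+y_*(x-\tau v_*)-\tfrac12\big(\gamma+G\varrho(y_*)\big).
\]
By \eqref{lip}, $D_*$ is Lipschitz and $\partial_xD_*=y_*-Gf(y_*)\ge\sqrt{y_*^2-A_*^2}$. So its zero set is a Lipschitz graph $x=X(\tau)$.

We have $\Re(z_*x+iz_*^2t)=y_*(x-\e t\,v_*)$. By Theorem~\ref{main}(iii), the two terms of $\chi$ in \eqref{darboux} have the exponential rates $\frac12(\gamma-G\varrho(y_*))\pm D_*$. Therefore, for $x\ne X(\tau)$,
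\begin{equation}\label{chi}
\e\ln\|\chi\|\to\tfrac12\big(\gamma-G\varrho(y_*)\big)+|D_*| .
\end{equation}
The first equation in \eqref{lax} gives
\[
\e\partial_x\|\chi\|^2=2y_*\big(|\chi_1|^2-|\chi_2|^2\big),\qquad
\e\partial_x\big(|\chi_1|^2-|\chi_2|^2\big)=2y_*\|\chi\|^2+4\Re(q\overline{\chi_1}\chi_2).
\]
These imply $|\e\partial_x\ln\|\chi\||\le y_*$ and $|\tilde q|^2-|q|^2=2\e^2\partial_x^2\ln\|\chi\|$. For small $\e$ we have $a(z_*)\neq0$, so $\e\partial_x\ln\|\chi\|\to-y_*$ as $x\to-\infty$. Hence
\[
\frac1\e\int_{-\infty}^x\big(|\tilde q|^2-|q|^2\big)\dd\xi=2y_*+2\partial_x\big(\e\ln\|\chi\|\big),
\]
and \eqref{chi} gives the stated weak limit.

Finally, $(x,\tau)\mapsto(G\mu(y_*;x,\tau)+y_*(x-\tau v_*),\tau)$ is a bi-Lipschitz map of the plane. So for almost every $\gamma$ and $\tau$, the function $D_*$ is differentiable at $(X(\tau),\tau)$. At such points $\dot X\,(y_*-Gf)=y_*v_*-GJ$, which is the velocity law.\qed

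\appendix

\section{Spectral data of the pulse and proof of Proposition~\ref{spectral}}\label{wkb}

Throughout, $t=0$. We use the classical method of going around the turning points in the complex plane \cite{Fe}; for real potentials see also \cite{FK,HK}. We give the details because we need complex potentials and second differences.

\subsection{Diagonalization}
Let $\chi$ solve the first equation in \eqref{lax}, and set $V_\pm=e^{-iS/2}\chi_1\pm e^{iS/2}\chi_2$. Then
\begin{equation}\label{Vsys}
\e V_+'=\big(z-\tfrac i2\e S'-A\big)V_-,\qquad\e V_-'=\big(z-\tfrac i2\e S'+A\big)V_+ .
\end{equation}
Choose a branch of $h=\big(\frac{z-A}{z+A}\big)^{1/4}$ and put $\lambda=(z+A)h^2$, so that $\lambda^2=z^2-A^2$. Substituting $V_+=h(c_1+c_2)$ and $V_-=h^{-1}(c_1-c_2)$ gives
\begin{equation}\label{diag}
c'=\begin{pmatrix}\varpi&R_+\\R_-&-\varpi\end{pmatrix}c,\qquad
\varpi=\frac\lambda\e-\frac{izS'}{2\lambda},\qquad
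R_\pm=\frac{zA'}{2\lambda^2}\pm\frac{iAS'}{2\lambda}.
\end{equation}
Replacing $h$ by $ih$ changes the sign of $\lambda$ and exchanges $c_1$ and $c_2$, up to the factor $-i$.

\begin{lemma}\label{cone}
Let $K\ge1$ and $2K^2\e\le1$. Consider a path $x(s)$, parametrized by arclength, along which $\Re(\lambda\dot x)\ge1/K$, $|zS'/\lambda|\le K$ and $|R_\pm|\le K$. If $|c_2/c_1|\le2K^2\e$ at its initial point, the same holds along the whole path, and $\ln c_1$ changes by
\[
\int\varpi\dd x+O\Big(K^2\e\int|R_+|\,|\mathrm dx|\Big).
\]
\end{lemma}

\begin{proof}
The ratio $m=c_2/c_1$ satisfies $m'=-2\varpi m+R_--R_+m^2$. So $\mathrm d|m|/\mathrm ds\le-2|m|/(K\e)+3K$ while $|m|\le1$. This is negative when $|m|=2K^2\e$. Finally, $(\ln c_1)'=\varpi+R_+m$.
\end{proof}

Apply the lemma to $\Phi$ on a real half-line $(-\infty,x]$ on which $\Re\lambda$ is bounded below, with $h\to1$ at $-\infty$. Here $K$ is a constant, $c_2/c_1\to0$ at $-\infty$, and $R_\pm$ is integrable. We obtain
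\begin{equation}\label{left}
c_2/c_1=O(\e),\qquad\e\ln c_1(x)=zx+\int_{-\infty}^x(\lambda-z)\dd\xi-\tfrac i2\e S(x)+O(\e).
\end{equation}
For $z\in\HH\setminus(0,A_*]$ this holds on the whole line, locally uniformly in $z$. Since $a=\lim_{x\to+\infty}\phi_1$, part (i) of the proposition follows from \eqref{weylpot}.

In the same way, let $\Re\lambda$ be bounded below on $[x,\infty)$, with $h\to1$ at $+\infty$. Then the solution $\Psi$ satisfies
\begin{equation}\label{right}
c_1/c_2=O(\e),\qquad\e\ln c_2(x)=-zx+\int_x^\infty(\lambda-z)\dd\xi+\tfrac i2\e S(x)+O(\e).
\end{equation}

\subsection{Analytic approximation and paths}
Fix $y\in(0,A_*)$ and points $p_-<x_-<x_0<x_+<p_+$, where $A(x_0)=A_*$. All estimates below are locally uniform in $y$.

If $q_0$ is analytic, let $r>0$ be small and fixed. Otherwise let $r=\e^\sigma$, with $\sigma>0$ small, and approximate $A$ and $S$ as follows. Multiply them by a cutoff equal to one near $[p_-,p_+]$, and smoothly remove the frequencies above $r^{-1/2}$. The results are real entire functions. Each of their derivatives is bounded uniformly in $|\Im x|\le r^{1/2}$. They differ from $A$ and $S$ by $O(\e^\infty)$ in every $C^k[p_-,p_+]$.

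Until Section~\ref{back} we use these approximants in \eqref{Vsys}. We let $\hat\Phi$ and $\hat\Psi$ be the solutions with the same values of $V_\pm$ as $\Phi$ at $p_-$ and as $\Psi$ at $p_+$, respectively.

Take the branch of $\lambda$ that is positive at $p_-$ and holomorphic around the interval $[x_-,x_+]$. It is negative at $p_+$. On the upper and lower sides of the interval it equals $\lambda_\pm=\mp i\sqrt{A^2-z^2}$.

At $z=y$ put $\zeta=\int_{x_-}^x\lambda\dd x$, continued above $x_-$. Then $\zeta=-\frac23(-\xi)^{3/2}$, where $\xi(x)$ is holomorphic and $\xi'$ is bounded below on $[p_-,x_0]$. The upper side of $[p_-,x_0]$ corresponds to $\pi\ge\arg\zeta\ge-\pi/2$, and $\zeta(x_0)=-i\Theta_0$ with $\Theta_0>0$. We use the following paths.
\begin{itemize}
\item From $p_-$, follow the real axis to $\zeta=-r$, and then the polygon with vertices $-r,\ ir,\ r,\ 2r-i\Theta_0$. Call its end point $x^+$; it lies above $x_0$.
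\item From $p_+$, reach $x^+$ by the corresponding polygon around $x_+$.
\item From $p_\pm$, reach $x^-=\overline{x^+}$ by the complex conjugate paths.
\item Join $x^-$ to $x^+$ by the segment from $\zeta=-2r-i\Theta_0$ to $\zeta=2r-i\Theta_0$, which passes through $x_0$.
\end{itemize}
These paths lie in $|\Im x|\le Cr^{2/3}$. On them $|\lambda|\ge cr^{1/3}$ and $\int|\mathrm dx|/|\lambda|\le C$. On the first four, $\Re(\lambda\dot x)\ge cr^{4/3}$. On the last one the same holds for $\lambda_+$ going up and for $\lambda_-$ going down. These bounds persist for $|z-y|\le r^2$, since $\lambda$ then changes by $O(r^{5/3})$. So Lemma~\ref{cone} applies, with $K=Cr^{-4/3}$.

\subsection{Two norming functions}
For a solution $\chi$, let $\ell_\pm(\chi)$ be the value at $x^\pm$ of the component $c_1$ that belongs to the branch $\lambda_\pm$. Let $e_\pm$ be the solution with $\ell_\mp(e_\pm)=0$ whose component belonging to $\lambda_\pm$ equals $1$ at $x_0$.

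By Lemma~\ref{cone} on the last path, $e_\pm$ is well defined and $\ell_\pm(e_\pm)\ne0$. Moreover $e_+(x_0)$ and $e_-(x_0)$ are close to the two eigenvectors, so they form a uniformly nondegenerate basis. Write
\[
\hat\Phi=\hat a_+e_++\hat a_-e_-,\qquad\hat\Psi=\hat d_+e_++\hat d_-e_-,
\]
so that $\hat a_\pm=\ell_\pm(\hat\Phi)/\ell_\pm(e_\pm)$, and likewise for $\hat d_\pm$. By Lemma~\ref{cone} these coefficients are holomorphic and nonzero for $|z-y|<r^2$. Up to constants in $\frac{i\pi}2\Z$,
\begin{equation}\label{coef}
\ln\hat a_\pm=\ln c_1(p_-)+\int_{p_-}^{x_0}\varpi\dd x+O(\e r^{-C}),\qquad
\ln\hat d_\pm=\ln c_2(p_+)+\int_{p_+}^{x_0}\varpi\dd x+O(\e r^{-C}).
\end{equation}
Here $c_1(p_-)$ and $c_2(p_+)$ are as in \eqref{left} and \eqref{right}. The integrals pass above the turning point for the sign $+$, and below it for the sign $-$.

Put $\hat b_\pm=\hat a_\pm/\hat d_\pm$. In $\hat b_+/\hat b_-$ the values at $p_\pm$ cancel, leaving the clockwise integral of $\varpi$ around $[x_-,x_+]$. For real $z$ this gives, with a real constant $\kappa$,
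\begin{equation}\label{quant}
\hat n_\e(z):=\frac\e{2\pi i}\ln\frac{\hat b_+}{\hat b_-}=n(z)+\e\Big(\kappa-\frac i2\varrho(z)v_0(z)\Big)+O(\e^2r^{-C}).
\end{equation}
On the whole disc, $\hat n_\e$ differs from the holomorphic loop integral of $\lambda/(2\pi i)$ by $O(\e r^{-C})$. Cauchy's estimates then give, for real $y'$ with $|y'-y|\le r^2/2$ and for $z=y'+O(\e)$,
\begin{equation}\label{quantder}
\hat n_\e^{(k)}(z)=n^{(k)}(y')+O(\e r^{-C}),\qquad k=1,2 .
\end{equation}
In both formulas we have used that the action integrals depend smoothly on $A$ and $S$, as the turning points are simple.

Likewise $\e\ln\hat b_+$ is bounded on the disc, and its first two derivatives are $O(r^{-C})$ on the smaller one. By \eqref{left}, \eqref{right} and \eqref{coef}, for $z=y'+O(\e)$,
\begin{equation}\label{modulus}
\e\ln|\hat b_+|=y'(x_-+x_+)+\Big(\int_{-\infty}^{x_-}-\int_{x_+}^\infty\Big)\big(\sqrt{y'^2-A^2}-y'\big)\dd x+o(1),
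\end{equation}
with $x_\pm=x_\pm(y')$. By \eqref{weylpot}, the right side is $(2\theta_+-G\varrho)(y')+o(1)$.

If $\hat n_\e(z)\in\e\Z$, then $\hat b_+=\hat b_-$, and so $\hat\Phi=\hat b_+\hat\Psi$. For analytic $q_0$ no approximation was made and $r$ is fixed. Taking $Z_\e=\hat n_\e^{-1}$ and $B_\e=\e\ln\hat b_+(Z_\e)$ then proves (ii) and (iii).

\subsection{Return to a smooth pulse}\label{back}
Now let $r=\e^\sigma$. Fix $C_0>\sup|S'|$, and restrict $z=y'+i\eta$ to the strip $|y'-y|<r^2/2$, $|\eta|<C_0\e$. On $[p_-,p_+]$, the propagator of \eqref{Vsys} from $x'$ to $x''$ has norm at most
\begin{equation}\label{prop}
\e^{-C}\exp\Big(\frac1\e\Big|\int_{x'}^{x''}\Re\sqrt{y'^2-A^2}\dd x\Big|\Big),
\end{equation}
both for the true and for the approximate coefficients.

To see this, use \eqref{diag} at distance more than $\e^{2/3}$ from the turning points $x_\pm(y')$. There the change of basis has polynomial condition number. Also $|R_\pm|$ has integral $O(\ln\frac1\e)$, and $|\Re\varpi|$ differs from $\e^{-1}\Re\sqrt{y'^2-A^2}$ by a function with bounded integral. Within distance $\e^{2/3}$ of the turning points use the variables $(\e^{-1/3}V_+,V_-)$, in which the coefficients of the system are $O(\e^{-2/3})$.

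Duhamel's formula and \eqref{prop} show that $\Phi-\hat\Phi$, at $x_0$ and in the variables $V_\pm$, is $O(\e^\infty)$ times
\[
|c_1(p_-)|\exp\Big(\frac1\e\int_{p_-}^{x_-}\sqrt{y'^2-A^2}\dd x\Big).
\]
By \eqref{coef} and the bound on $\int|\mathrm dx|/|\lambda|$, both $|\hat a_+|$ and $|\hat a_-|$ are comparable to this quantity in the strip. Hence the coefficients of $\Phi(x_0)$ in the basis $e_\pm(x_0)$ are $\hat a_\pm(1+O(\e^\infty))$. The same argument applies to $\Psi$.

Define $b_\pm$ and $n_\e$ from the true coefficients. They are holomorphic in the strip, and $n_\e(z)\in\e\Z$ implies $\Phi=b_+\Psi$. By Cauchy's estimates, $n_\e-\hat n_\e$ and $\ln(b_+/\hat b_+)$ are $O(\e^\infty)$ with all derivatives in a slightly narrower strip. So \eqref{quant}--\eqref{modulus} hold for $n_\e$ and $b_+$.

Choose $\sigma$ so small that all the factors $r^{-C}$ are at most $\e^{-1/2}$ and $r^2\gg\e^{1/2}$. For real $w$ with $|w-n(y)|\le\e^{1/2}$, the equation $n_\e(z)=w$ then has, by \eqref{quant} and \eqref{quantder}, the solution
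\[
Z_\e(w)=Z(w)-\frac{\e\kappa}{\varrho(Z)}+\frac{i\e}2v_0(Z)+O(\e^{3/2}),
\]
which lies in the narrower strip. By \eqref{quantder}, $\|Z_\e-Z\|_{C^2}=O(\e^{1/2})$. With $B_\e=\e\ln b_+(Z_\e)$, this proves (ii).\qed

\end{document}
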